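\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Two-generator groups of prime exponent]{Moments of plane paths, Engel Lie algebras, and two-generator groups of prime exponent}
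\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every sufficiently large prime $p$, the Lie ring of the two-generator Burnside group of exponent $p$ is shown to satisfy a relation of degree $2p$ that does not follow from the $(p-1)$-Engel identity. The relation comes from a two-generator finite $p$-group of class $2p$ whose Hughes subgroup is nontrivial and equal to its Frattini subgroup. This group is built from $\SL_2$-covariants of the moments of plane paths, with no use of computer calculations.
\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

Magnus \cite{Magnus} and Sanov \cite{Sanov} proved that the associated Lie ring of a group of prime exponent $p$ has characteristic $p$ and satisfies the $(p-1)$-Engel identity. So, if $B(d,p)$ is the free $d$-generator group of exponent $p$, and $\cE(d,p)$ is the free $d$-generator $(p-1)$-Engel Lie algebra over $\FF_p$, there is a graded epimorphism
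\begin{equation}\label{eq:EL}
\cE(d,p)\longrightarrow \cL\bigl(B(d,p)\bigr).
\end{equation}
Sanov showed that it is injective in degrees up to $2p-2$, and Kostrikin \cite{Kostrikin57} that for $d=2$ it is injective in degree $2p-1$ too. Whether it is an isomorphism is a classical question on the restricted Burnside problem (see \cite{VaughanLee}).

A closely related question was posed by Hughes \cite{Hughes}. Let $H_p(G)$ be the subgroup generated by the elements $g$ of a group $G$ with $g^p\neq 1$. If $H_p(G)\neq 1$, must its index be at most $p$? Wall found a counterexample for $p=5$ \cite{Wall67}, and later a multilinear identity of degree $2p-1$ that holds in $\cL(B(d,p))$ \cite{Wall74}. Whenever the kernel of \eqref{eq:EL} is nonzero in that degree for $d=3$, there is a counterexample of class $2p-1$ \cite{Khukhro81}. With the help of computer calculations, counterexamples have been obtained for all primes $5\leq p\leq 19$ \cite{Khukhro81,HavasVaughanLee}.

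Two generators pose a separate problem, because Wall's identity gives nothing new in its own degree. Indeed, for $p=5$ the map \eqref{eq:EL} is an isomorphism when $d=2$ \cite{HavasWallWamsley}, although it is not when $d=3$. The closest earlier result is due to Khukhro \cite{Khukhro82}, who showed for $p=7$ that \eqref{eq:EL} is not injective for $d=2$, and that there is a two-generator counterexample to the question of Hughes. We know of no earlier result of this kind for infinitely many primes.

\smallskip

Our aim is to settle both two-generator problems for all but finitely many primes.

\smallskip

We prove that there is a number $p_0$ such that, for every prime $p\geq p_0$:
\begin{itemize}
\item there is a two-generator finite $p$-group $G$ of class $2p$ with $H_p(G)=\Phi(G)\neq 1$, so that $\lvert G:H_p(G)\rvert=p^2$ (Theorem \ref{th:Hughes});
\item the map $\cE(2,p)\to\cL(B(2,p))$ has a nonzero kernel in degree $2p$ (Theorem \ref{th:Lie}).
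\end{itemize}
The class $2p$ is the least possible (Remark \ref{re:least}). The number $p_0$ comes from the Nullstellensatz and has not been computed, so we do not decide the primes below it.

\smallskip

Section \ref{se:moments} introduces a nilpotent group $K$ of class at most $9$, whose coordinates are the endpoint of a plane path and the moments of its winding number. (Such moments are known to be coordinates of the logarithm of the signature of a closed path \cite{BNQ}.) It also describes the \emph{lines} $t\mapsto gh^t$ of $K$ for large $t$.

In Section \ref{se:frames} it is proved, in characteristic $0$, that the two vectors that determine the projection of a line to the plane can be recovered asymptotically, up to their order, by polynomial covariants (Proposition \ref{pr:frame}). This is the only step that is not explicit, and it does not involve $p$.

Section \ref{se:sums} constructs two polynomial maps on $K$ whose restrictions to any line have the same coefficient of $t^{p-1}$ modulo $p$. Their difference yields a function with prescribed sums along all lines (Corollary \ref{co:U}).

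Sections \ref{se:groups} and \ref{se:Lie} turn this function into a finite $p$-group and into a new Lie relation, respectively.

\bigskip

\emph{Throughout, $p$ denotes a prime greater than $9$ and, from \S\ref{ss:modp} on, $N=p-1$. The terms of the lower central series of $G$ are written $\gamma_n(G)$, and $\cL(G)=\bigoplus_n\gamma_n(G)/\gamma_{n+1}(G)$.}

\bigskip

\section{A group of moments and its lines}\label{se:moments}

We begin with the group on which all our functions will be defined.

Let $R$ be a commutative ring in which $9!$ is invertible, and let $V=R^2$, with coordinate functions $\alpha,\beta$. Write $u\wedge v=\alpha(u)\beta(v)-\beta(u)\alpha(v)$. Let $\cM$ be the dual of the module of polynomials of degree at most $7$ on $V$. For $u,v\in V$ and $\mu\in\cM$, define $\tau_u\mu$ and $T(u,v)$ in $\cM$ by
\[
(\tau_u\mu)(\varphi)=\mu\bigl(\varphi(u+\cdot)\bigr),\qquad
T(u,v)(\varphi)=(u\wedge v)\int_0^1\!\!\int_0^s\varphi(su+\sigma v)\,d\sigma\,ds.
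\]
Integrals of polynomials are taken formally. Over the reals, $T(u,v)$ is integration over the oriented triangle with vertices $0,u,u+v$.

\begin{definition}\label{df:K}
The \emph{group of moments} is $K=K(R)=V\times\cM$, with product
\[
(u,\mu)(v,\nu)=\bigl(u+v,\ \mu+\tau_u\nu+T(u,v)\bigr).
\]
\end{definition}

Associativity amounts to the polynomial identity
\[
T(u,v)+T(u+v,w)=\tau_uT(v,w)+T(u,v+w).
\]
This holds because, over the reals, both sides integrate against the winding number of the quadrilateral $0,u,u+v,u+v+w$. The group $\GL_2(R)$ acts on $K$ by the automorphisms
\[
\gamma\cdot(e,\mu)=\bigl(\gamma e,\ \varphi\mapsto \det(\gamma)\,\mu(\varphi\circ\gamma)\bigr).
\]

Give weight $1$ to the coordinates of $e$, and weight $i+j+2$ to $\mu(\alpha^i\beta^j)$. If a polynomial function $f$ on $K$ has weight at most $w$, then $g\mapsto f(gh)-f(g)$ has weight at most $w-1$, for any $h\in K$. In particular $K$ is nilpotent of class at most $9$.

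For $Z\in V$ and $\nu\in\cM$, the map
\[
h(t)=\Bigl(tZ,\ \int_0^t\tau_{\theta Z}\nu\,d\theta\Bigr)
\]
is a homomorphism $R\to K$. The operator $\int_0^1\tau_{\theta Z}\,d\theta$ is unipotent, so every $h\in K$ equals $h(1)$ for a unique pair $(Z,\nu)$. Hence $K(\FF_p)$ has exponent $p$. For $g=(A,m)$, the \emph{line} through $g$ with direction $h$ is
\begin{equation}\label{eq:line}
g\,h(t)=\Bigl(A+tZ,\ m+\int_0^t\tau_{\theta Z}\lambda\,d\theta+T(A,tZ)\Bigr),\qquad \lambda=\tau_A\nu .
\end{equation}
This notation for lines is kept in the whole paper, together with $\Delta=A\wedge Z$.

\begin{definition}\label{df:frame}
A \emph{frame} is a pair $(A,Z)$ of vectors with $\Delta=A\wedge Z$ invertible. Its coordinates $s,\sigma$ are given by $w=s(w)A+\sigma(w)Z$. For a polynomial $\varphi=\varphi(s,\sigma)$ and $\mu\in\cM$, put
\[
\overline\varphi(s)=\int_0^1\varphi(s,\sigma)\,d\sigma,\qquad
J_\varphi(\mu;A,Z)=\bigl(\mu-T(A,Z)\bigr)(\varphi).
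\]
Denote by $\cF(A,Z)$ the set of those $\mu$ with $J_\varphi(\mu;A,Z)=0$ whenever $\overline\varphi=0$.
\end{definition}

Write $\varphi^{\mathsf t}(s,\sigma)=\varphi(\sigma,s)$. Since $T(A,Z)-T(Z,A)$ is integration over the parallelogram spanned by $A$ and $Z$, we have
\begin{equation}\label{eq:swap}
J_\varphi(\mu;Z,A)=J_{\varphi^{\mathsf t}}(\mu;A,Z)\qquad\text{if }\int_0^1\!\!\int_0^1\varphi\,d\sigma\,ds=0.
\end{equation}

\begin{lemma}\label{le:rescale}
Consider a line \eqref{eq:line} with $\Delta$ invertible. Let $\varepsilon=1/t$, and let $\gamma_t$ be the linear map with $A\mapsto A$ and $Z\mapsto tZ$. Then $g\,h(t)=\gamma_t\cdot(A+Z,\mu_\varepsilon)$, where $\mu_\varepsilon=\mu_0+\varepsilon\mu'+\cdots$ is a polynomial in $\varepsilon$ and
\begin{align*}
\mu_0(\varphi)&=T(A,Z)(\varphi)+\lambda(\overline\varphi),\\
\mu'(\varphi)&=m\bigl(\varphi(s,0)\bigr)+\lambda\bigl(\sigma\,(\varphi(s,1)-\varphi(s,0))\bigr).
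\end{align*}
In particular, $\mu_0\in\cF(A,Z)$.
\end{lemma}

\begin{proof}
Applying $\gamma_t^{-1}$ to \eqref{eq:line} gives
\[
\mu_\varepsilon(\varphi)=T(A,Z)(\varphi)+\int_0^1\lambda\bigl(\varphi(s,\theta+\varepsilon\sigma)\bigr)\,d\theta+\varepsilon\, m\bigl(\varphi(s,\varepsilon\sigma)\bigr),
\]
and it remains to expand in $\varepsilon$.
\end{proof}

An \emph{invariant of index $k$} is a polynomial function $f$ on $K$ with $f(\gamma\cdot g)=\det(\gamma)^kf(g)$. A \emph{covariant of index $k$} is a polynomial map $W\colon K\to V$ with $W(\gamma\cdot g)=\det(\gamma)^k\gamma W(g)$. Their weights are $2k$ and $2k+1$. By Lemma \ref{le:rescale},
\begin{equation}\label{eq:along}
f\bigl(g\,h(t)\bigr)=t^kf(A+Z,\mu_\varepsilon),\qquad
W\bigl(g\,h(t)\bigr)=t^k\gamma_tW(A+Z,\mu_\varepsilon).
\end{equation}

\bigskip

\section{Frames and covariants}\label{se:frames}

Here $R=\CC$. We will see that $A+Z$ and an element of $\cF(A,Z)$ determine the unordered pair $\{A,Z\}$, and that they do so through polynomial covariants.

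\subsection{Variation of a frame}

For $\mu\in\cF(A,Z)$, there is a linear form $\lambda$ on polynomials in $s$ with $J_\varphi(\mu;A,Z)=\lambda(\overline\varphi)$ for all $\varphi$. This agrees with the notation of Lemma \ref{le:rescale}.

\begin{lemma}\label{le:variation}
Let $\mu\in\cF(A,Z)$, let $\overline\varphi=0$, and put $\varphi^\sharp(s)=\int_0^1\sigma\varphi\,d\sigma$. Replace $(A,Z)$ by $(A+\delta,Z-\delta)$, with $\delta=\delta_1A+\delta_2Z$. Then, to first order in $\delta$, $J_\varphi(\mu;A,Z)$ changes by
\[
\delta_1\Bigl(\Delta\varphi^\sharp(1)+\lambda\bigl((\varphi^\sharp)'\bigr)\Bigr)
+\delta_2\Bigl(\Delta\int_0^1s\varphi(s,0)\,ds+\lambda\bigl(s\varphi(s,0)+(1-s)\varphi(s,1)\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
To first order, $s$, $\sigma$ and $\Delta$ change by $-(s-\sigma)\delta_1$, $-(s-\sigma)\delta_2$ and $\Delta(\delta_1-\delta_2)$. Writing $\iint$ for the integral over $0\leq\sigma\leq s\leq1$, the coefficients of $\delta_1$ and $\delta_2$ are therefore
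\begin{gather*}
-\Delta\iint\partial_s\bigl((s-\sigma)\varphi\bigr)-\lambda\bigl(\overline{(s-\sigma)\partial_s\varphi}\bigr),\\
-\Delta\iint\partial_\sigma\bigl((s-\sigma)\varphi\bigr)-\lambda\bigl(\overline{(s-\sigma)\partial_\sigma\varphi}\bigr).
\end{gather*}
Now integrate, using $\overline\varphi=0$.
\end{proof}

For the rest of the section fix $e=(1,0)$, and put $\eta(w)=w\wedge e$. Let $\Sigma$ be the reduced variety of the pairs $(\mu,A)$ such that, with $Z=e-A$, we have $\Delta\neq0$ and $\mu\in\cF(A,Z)\cup\cF(Z,A)$.

\begin{lemma}\label{le:immersion}
The variety $\Sigma$ has no nonzero tangent vector of the form $(0,\delta)$.
\end{lemma}

\begin{proof}
Let $(0,\delta)$ be tangent at $(\mu,A)$. By symmetry, assume $\mu\in\cF(A,Z)$. Take $\varphi=\pi(s)q(\sigma)$, with $\deg\pi\leq2$, $\deg q\leq3$ and $\int_0^1q=0$. The linear forms $\int_0^1\sigma q$, $q(0)$, $q(1)$ are independent on the space of these $q$. So, if $\delta$ annihilates $J_\varphi$ for a given $\pi$ and all $q$, Lemma \ref{le:variation} gives
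\begin{equation}\label{eq:three}
\delta_1\bigl(\Delta\pi(1)+\lambda(\pi')\bigr)=\delta_2\Bigl(\Delta\int_0^1s\pi\,ds+\lambda(s\pi)\Bigr)=\delta_2\,\lambda\bigl((1-s)\pi\bigr)=0.
\end{equation}

Suppose first $\mu\notin\cF(Z,A)$, and choose $\psi$ with $\overline\psi=0$ and $J_\psi(\mu;Z,A)\neq0$. The product $J_\varphi(\,\cdot\,;A,Z)J_\psi(\,\cdot\,;Z,A)$ vanishes on $\Sigma$, so \eqref{eq:three} holds for every $\pi$. The choice $\pi=1$ gives $\delta_1=0$. The second expression with $\pi=1-s$, minus the third with $\pi=s$, gives $\delta_2\Delta/6=0$.

Suppose now $\mu\in\cF(Z,A)$. By \eqref{eq:swap}, $\lambda(\pi)=0$ whenever $\int_0^1\pi=0$, so $\lambda=c\int_0^1$ for a scalar $c$. For such $\pi$, the function $J_\varphi$ itself vanishes on $\Sigma$, again by \eqref{eq:swap}, and \eqref{eq:three} holds. The choice $\pi=6s^2-6s+1$ gives $\delta_1=0$. The choice $\pi=2s-1$ gives $\delta_2(\Delta+c)=\delta_2c=0$, so $\delta_2=0$.
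\end{proof}

\subsection{Uniqueness of the frame}

We need to let $\Delta$ vanish. Given a linear form $\sigma$ with $\sigma(e)=1$, and any $\Delta\in\CC$, define $Z$ by $\sigma(Z)=1$ and $\eta(Z)=-\Delta$, and put $A=e-Z$. Then $A\wedge Z=\Delta$. Let $\cF[\sigma,\Delta]$ be the set of those $\mu\in\cM$ such that
\begin{equation}\label{eq:F}
\mu(\partial_Zk)=\Delta\int_0^1k(\theta e)\,d\theta
\end{equation}
for all polynomials $k$ of degree at most $8$ divisible by $\sigma(1-\sigma)$.

If $\Delta\neq0$, then $(A,Z)$ is a frame with coordinates $s=\sigma+\eta/\Delta$ and $\sigma$. The polynomials $\partial_Zk$ are then exactly those with $\overline\varphi=0$, and the right side of \eqref{eq:F} is $T(A,Z)(\partial_Zk)$. Hence $\cF[\sigma,\Delta]=\cF(A,Z)$. Every frame with $A+Z=e$ arises in this way.

\begin{lemma}\label{le:unique}
If $\Delta\neq0$ and $\cF[\sigma,\Delta]\cap\cF[\sigma',\Delta']\neq\emptyset$, then $(A',Z')$ is either $(A,Z)$ or $(Z,A)$.
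\end{lemma}

\begin{proof}
Let $\mu$ be in the intersection. The vector $\Delta Z'-\Delta'Z$ is annihilated by $\eta$, so it equals $\omega e$ for a scalar $\omega$.

Assume $\omega\neq0$, and suppose that $\sigma'(Z)\neq0$. With $H(x)=\int_0^xu^2(1-u)^2\,du$, consider the polynomial of degree at most $7$
\[
k=H(\sigma)-\frac{1}{\sigma'(Z)}\,\frac{dH}{dx}(\sigma)\;\sigma'(1-\sigma')(1-2\sigma').
\]
Then $\partial_{Z'}k$ is divisible by $\sigma(1-\sigma)$, and $\partial_Zk$ is divisible by $\sigma'(1-\sigma')$. Computing $\mu(\partial_Z\partial_{Z'}k)$ in two ways by \eqref{eq:F}, we get
\[
0=\int_0^1(\partial_{\Delta Z'-\Delta'Z}\,k)(\theta e)\,d\theta=\omega\bigl(k(e)-k(0)\bigr)=\omega/30,
\]
which is absurd. Thus $\sigma'(Z)=0$, and the symmetric argument gives $\sigma(Z')=0$. The latter makes $Z'$ a multiple of $A$, and the former gives $\sigma'(A)=1=\sigma'(Z')$. Hence $Z'=A$ and $A'=Z$.

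Assume $\omega=0$. Then $Z'=(\Delta'/\Delta)Z$ and $\Delta'\neq0$. If $\sigma'=\sigma$, it follows that $Z'=Z$. Otherwise $\sigma,\sigma'$ are coordinates on $V$. Take a monic quartic $q_0$ such that $q_0(s)$ vanishes at the four points with $\sigma,\sigma'\in\{0,1\}$, and let $q$ be the product of $q_0$ and its complex conjugate. Division with remainder gives $q(s)=k-k'$, with $k$ and $k'$ of degree at most $8$ and divisible by $\sigma(1-\sigma)$ and $\sigma'(1-\sigma')$, respectively. As $\partial_Zs=0$, we have $\partial_Zk=\partial_Zk'=(\Delta/\Delta')\partial_{Z'}k'$. Now \eqref{eq:F} gives $\int_0^1q(\theta)\,d\theta=0$, contradicting $q=\lvert q_0\rvert^2$ on $[0,1]$.
\end{proof}

\subsection{Polynomial recovery of the frame}

\begin{proposition}\label{pr:frame}
For every sufficiently large odd $k$, there is a covariant $W_k$ of index $k$, with rational coefficients, such that
\[
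W_k(A+Z,\mu)=\Delta^k(A-Z)
\]
for every frame $(A,Z)$ and every $\mu\in\cF(A,Z)$.
\end{proposition}

\begin{proof}
Every frame is $\SL_2$-conjugate to one with $A+Z=e$ and $\sigma=\alpha$, so we restrict to these. The proof has four steps.

\smallskip

\emph{Step 1: coordinates.} In the coordinates $\sigma,\eta$ we have $\partial_Z=\partial_\sigma-\Delta\partial_\eta$. The polynomials $\eta^j$ ($j\leq7$) and $\partial_Z\bigl(\sigma^{i+1}(1-\sigma)\eta^j\bigr)$ ($i+j\leq6$) are related to the monomials of degree at most $7$ by a triangular matrix, whose diagonal entries are nonzero constants. Hence the pairs $(\Delta,\mu)$ with $\mu\in\cF[\alpha,\Delta]$ form an affine space, with coordinate ring
\[
\cA=\CC[\Delta,P_0,\ldots,P_7],\qquad P_j=\mu(\eta^j).
\]
The diagonal matrices that fix $e$ show that $\mu(\sigma^i\eta^j)$ is homogeneous of degree $j+1$, where $\deg\Delta=1$ and $\deg P_j=j+1$.

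Let $\Lambda\subseteq\cA$ consist of the restrictions of the $\SL_2$-invariant polynomials on $K$. Let $\cW$ be the $\Lambda$-module of the restrictions of the $\SL_2$-equivariant polynomial maps $K\to V$. Put
\[
D=\Delta(A-Z),\qquad \Lambda'=\Lambda[\Delta^2,\ W\wedge D: W\in\cW]\subseteq\cA .
\]

\smallskip

\emph{Step 2: finiteness.} The $P_j$ lie in $\Lambda$, and so does
\[
Q=\mu(\eta^3)\mu(\sigma^2\eta)-\mu(\sigma\eta^2)^2=\tfrac12(\mu\otimes\mu)\bigl((v\wedge e)(w\wedge e)(v\wedge w)^2\bigr),
\]
where $v,w$ are the variables of the two copies of $\mu$. For $\Delta\neq0$, the polynomial $\varphi=\sigma\eta^2-\eta^2/2+\Delta\eta/6$ satisfies $\overline\varphi=0$ and
\[
T(A,Z)(\varphi)=\Delta^3\Bigl(\frac1{60}-\frac1{24}+\frac1{36}\Bigr)=\frac{\Delta^3}{360}.
\]
So $\mu(\sigma\eta^2)=P_2/2-\Delta P_1/6+\Delta^3/360$ in $\cA$. Thus $Q$ has degree $6$ in $\Delta$, with constant leading coefficient, and $\cA$ is finite over $\CC[P_0,\ldots,P_7,Q]$. It follows that $\Lambda$ and $\Lambda'$ are finitely generated, and that $\Lambda\subseteq\Lambda'\subseteq\cA$ are finite extensions.

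Moreover, at a point with $\Delta\neq0$, one of $P_1,P_2,P_3,Q$ is nonzero. Each of them has the form $W\wedge e$ with $W\in\cW$, as their expressions show.

\smallskip

\emph{Step 3: $\Lambda$ and $\Lambda'$ agree locally where $\Delta\neq0$.} Let $z$ be a closed point of $\Spec\cA$ with $\Delta(z)\neq0$, and let $z_0$ be its image in $\Spec\Lambda$. Choose $W\in\cW$ such that $I=W\wedge e$ does not vanish at $z$.

On the open set $I\neq0$ there is a unique element of $\SL_2$ that fixes $e$ and takes $W$ to the second coordinate axis. Applying it to $\mu$, $A$ and $Z$, we get $\tilde\mu$, $\tilde A$ and $\tilde Z$. The coordinates of $\tilde\mu$ are the values of $\mu$ on the monomials in $\eta$ and $(W\wedge\,\cdot\,)/I$. They lie in $\Lambda[1/I]$ and, together with $1/I$, they generate it. Every element of $\cW$ is a combination of $e$ and $W$ over $\Lambda[1/I]$, and $D\wedge e=2\Delta^2$. Hence $\Lambda'[1/I]$ is generated over $\Lambda[1/I]$ by
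\[
\Delta^2\qquad\text{and}\qquad (W\wedge D)/I=\Delta\,\alpha(\tilde A-\tilde Z).
\]
In this way $Y=\Spec\Lambda'[1/I]$ is a reduced subvariety of $\cM\times\CC^2$, and its map to $\Spec\Lambda[1/I]$ is the first projection.

Every point of $Y$ lifts to $\Spec\cA$. By Lemma \ref{le:unique}, all the points of $\Spec\cA$ over $z_0$ have the same unordered pair $\{\tilde A,\tilde Z\}$. So only one point of $Y$ lies over $z_0$.

The map $\tilde A\mapsto\bigl(\Delta^2,\Delta\,\alpha(\tilde A-\tilde Z)\bigr)$ is an \'etale double cover where $\Delta\neq0$, and its fibres are the pairs $\{\tilde A,\tilde Z\}$. The pullback of $Y$ along this cover is reduced and contained in $\Sigma$. By Lemma \ref{le:immersion}, the fibre of $Y$ over $z_0$ has no nonzero tangent vector. It is therefore a single reduced point, and Nakayama's lemma shows that $\Lambda'/\Lambda$ vanishes after localization at $z_0$.

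\smallskip

\emph{Step 4: conclusion.} With $z$ and $W$ as above, there is then $u\in\Lambda$ with $u(z)\neq0$ and $u\Lambda'\subseteq\Lambda$. The identity
\[
(W\wedge e)D=2\Delta^2W+(W\wedge D)e
\]
shows that $uI$ belongs to the ideal $\{u'\in\Lambda': u'\Lambda'D\subseteq\cW\}$ of $\Lambda'$. So this ideal has no zero with $\Delta\neq0$, and by the Nullstellensatz it contains $\Delta^{2j}$ for all large $j$. Hence $\Delta^k(A-Z)\in\cW$ for all large odd $k$. By homogeneity, it is the restriction of a covariant of index $k$. This is a linear condition defined over $\QQ$, so it has a rational solution.
\end{proof}

\bigskip

\section{Sums along lines}\label{se:sums}

The sum over $\FF_p$ of a polynomial in $t$ of degree at most $2(p-1)$ is minus the sum of its coefficients of $t^{p-1}$ and $t^{2(p-1)}$. As in the classical computation of Hasse invariants, the middle coefficient is the hard one to control. We produce it in two different ways, so that it can be cancelled.

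Fix the integers
\[
(c_0,c_1,c_2,c_3)=(26,-84,100,-40),
\]
put $\bar c_j=c_j+\cdots+c_3$, and consider the cubics
\begin{align*}
a(s)&=-\textstyle\sum_j(j+1)c_js^j=-26+168s-300s^2+160s^3,\\
b(s)&=-\textstyle\sum_j(j+1)\bar c_js^j=-2+48s-180s^2+160s^3,\\
r(s)&=\textstyle\sum_j\bar c_js^j=2-24s+60s^2-40s^3.
\end{align*}
Direct computation gives
\begin{equation}\label{eq:abr}
\begin{gathered}
\sum_kc_k=2,\qquad \sum_k(k+2)c_k=0,\qquad sa+(1-s)b=-r,\\
\int_0^1a\,ds=-2,\qquad\int_0^1b\,ds=2,\qquad\int_0^1sa\,ds=0 .
\end{gathered}
\end{equation}
To a line \eqref{eq:line} with $\Delta$ invertible, attach the vector
\begin{equation}\label{eq:rho}
\rho=\Bigl(m\bigl(a(s)\bigr)+\lambda\bigl(\sigma\,(b(s)-a(s))\bigr)\Bigr)Z+\lambda\bigl(r(s)\bigr)A .
\end{equation}

\subsection{A covariant in characteristic zero}

\begin{proposition}\label{pr:C}
There is a positive integer $n_0$ with the following property. For every even $N\geq n_0$ there is a covariant $C$ of index $N$, with coefficients in $\ZZ[1/n_0]$, such that $C(g\,h(t))$ has degree at most $N$ in $t$ for every line, and its coefficient of $t^N$ is $\Delta^{N-1}\rho$ when $\Delta\neq0$.
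\end{proposition}

\begin{proof}
The cubics $u_0=1-9\sigma+18\sigma^2-10\sigma^3$ and $u_1=3\sigma-12\sigma^2+10\sigma^3$ are orthogonal to $1$ and $\sigma$ on $[0,1]$. They satisfy $u_i(j)=\delta_{ij}$ for $j=0,1$, and $2u_0-2u_1=r(\sigma)$. By \eqref{eq:abr}, the polynomial $\kappa=a(s)u_0(\sigma)+b(s)u_1(\sigma)$ has the properties
\begin{equation}\label{eq:kappa}
\overline\kappa=\kappa^\sharp=0,\qquad \kappa(s,0)=a,\qquad\kappa(s,1)=b,\qquad \overline{\kappa^{\mathsf t}}=-r .
\end{equation}
For a frame $(A,Z)$, define
\[
\cC(\mu;A,Z)=\Delta^{-1}\bigl(J_\kappa(\mu;A,Z)\,Z-J_{\kappa^{\mathsf t}}(\mu;A,Z)\,A\bigr).
\]
By \eqref{eq:swap}, this is unchanged when $A$ and $Z$ are interchanged.

Fix an odd $k$ such that $W_k$ and $W_{k+2}$ exist as in Proposition \ref{pr:frame}. For a variable point $(e,\mu)$ of $K$, put
\[
f_1=\tfrac12W_k\wedge e,\qquad f_2=\tfrac12W_{k+2}\wedge e .
\]
These are invariants of indices $k+1$ and $k+3$. Their values at $(A+Z,\mu)$, for $\mu\in\cF(A,Z)$, are $\Delta^{k+1}$ and $\Delta^{k+3}$. Where $f_1f_2\neq0$, take a square root $\hat\Delta$ of $f_2/f_1$ and put
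\[
\hat A=\tfrac12\bigl(e+\hat\Delta W_k/f_1\bigr),\qquad \hat Z=\tfrac12\bigl(e-\hat\Delta W_k/f_1\bigr).
\]
Then $\hat A\wedge\hat Z=\hat\Delta$, and changing the sign of $\hat\Delta$ interchanges $\hat A$ and $\hat Z$. So $\cC(\mu;\hat A,\hat Z)$ is an even Laurent polynomial in $\hat\Delta$, with coefficients in $\QQ[K][1/f_1]$. For $j$ large enough,
\[
C_0(e,\mu)=(f_1f_2)^j\,\cC(\mu;\hat A,\hat Z)
\]
is therefore a polynomial covariant, of even index $n=j(2k+4)$.

Take a line with $\Delta\neq0$, and evaluate at the point $(A+Z,\mu_\varepsilon)$ of Lemma \ref{le:rescale}, using the root $\hat\Delta=\Delta+O(\varepsilon)$. At $\varepsilon=0$ we have $(\hat A,\hat Z)=(A,Z)$, so
\[
\hat A=A+\varepsilon(\delta_1A+\delta_2Z)+O(\varepsilon^2)
\]
for some $\delta_1,\delta_2$. Lemma \ref{le:variation}, with \eqref{eq:abr} and \eqref{eq:kappa}, gives
\begin{align*}
J_\kappa(\mu_\varepsilon;\hat A,\hat Z)&=\varepsilon\bigl(\mu'(\kappa)-\delta_2\lambda(r)\bigr)+O(\varepsilon^2),\\
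J_{\kappa^{\mathsf t}}(\mu_\varepsilon;\hat A,\hat Z)&=-\lambda(r)+O(\varepsilon).
\end{align*}
The unknown $\delta_2$ cancels in the $Z$-component of $\cC$, and we obtain
\[
C_0(A+Z,\mu_\varepsilon)=\Delta^{n-1}\Bigl(\bigl(\lambda(r)+O(\varepsilon)\bigr)A+\bigl(\varepsilon\mu'(\kappa)+O(\varepsilon^2)\bigr)Z\Bigr).
\]
Now $\mu'(\kappa)=m(a)+\lambda(\sigma(b-a))$. So \eqref{eq:along} shows that $C_0(g\,h(t))$ has degree at most $n$, with coefficient $\Delta^{n-1}\rho$ at $t^n$. The degree bound extends to the lines with $\Delta=0$ by density.

In the same way, $f_1(g\,h(t))$ and $f_2(g\,h(t))$ have leading terms $(\Delta t)^{k+1}$ and $(\Delta t)^{k+3}$. As $\gcd(k+1,k+3)=2$, every large even $N$ equals $n+i_1(k+1)+i_2(k+3)$ with $i_1,i_2\geq0$. Take $C=f_1^{i_1}f_2^{i_2}C_0$. Only the denominators of $f_1$, $f_2$ and $C_0$ occur in it.
\end{proof}

\subsection{A polynomial map in characteristic \texorpdfstring{$p$}{p}}\label{ss:modp}

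We now work over an algebraic closure of $\FF_p$, with $N=p-1$. For a form $\psi$ on $V$, let $\nabla\psi=(-\partial_\beta\psi,\partial_\alpha\psi)$. In the coordinates of a frame,
\begin{equation}\label{eq:nabla}
\nabla\psi=\Delta^{-1}\bigl((\partial_s\psi)Z-(\partial_\sigma\psi)A\bigr).
\end{equation}
Writing $[\theta^k]$ for the coefficient of $\theta^k$, define $S_\psi\colon K\to V$ by
\[
S_\psi(e,\mu)=\sum_{k=0}^3c_k\,\mu\Bigl(w\mapsto[\theta^k]\,(\nabla\psi)(e-\theta w)\Bigr).
\]
By \eqref{eq:line}, $S_\psi(g\,h(t))$ has degree at most $\deg\psi$ in $t$. Put $\chi=\alpha^N\beta^N$ and $S=S_\chi$. This map has weight $2N+1$.

\begin{proposition}\label{pr:S}
The coefficient of $t^{2N}$ in $S(g\,h(t))$ is $\Delta\,(\nabla\chi)(Z)$. If $\Delta\neq0$, the coefficient of $t^N$ is $\Delta^{N-1}\rho$.
\end{proposition}

\begin{proof}
Let $\mu^t$ be the second component of \eqref{eq:line}. If $\varphi$ is a form of degree $k$, then $\mu^t(\varphi)$ has leading term
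\[
t^{k+1}\varphi(Z)\Bigl(\frac{\Delta}{(k+1)(k+2)}+\frac{\lambda(1)}{k+1}\Bigr).
\]
Since $\nabla\chi$ has degree $2N-1\equiv-3\pmod p$, we have
\[
[\theta^k](\nabla\chi)(Z-\theta Z)=\binom{k+2}{2}(\nabla\chi)(Z)\qquad(k\leq3).
\]
So the coefficient of $t^{2N}$ is $\frac12\sum_kc_k\bigl(\Delta+(k+2)\lambda(1)\bigr)(\nabla\chi)(Z)$, and the first claim follows from \eqref{eq:abr}.

Let $\Delta\neq0$. Modulo the ideal $(\alpha^p,\beta^p)$, the forms of degree $2N$ are a one-dimensional space, on which linear substitutions act by $\det^N$. Hence
\[
\chi=\Delta^N(s\sigma)^N+\alpha^p\psi_1+\beta^p\psi_2,
\]
with $\psi_1,\psi_2$ of degree $N-1$. We have $S_{\alpha^p\psi_1}(e,\mu)=\alpha(e)^pS_{\psi_1}(e,\mu)$. Along the line, this is a polynomial in $t^p$ times a polynomial of degree less than $N$, so it has no term in $t^N$. The same holds for $\beta^p\psi_2$. We may thus replace $\chi$ by $\Delta^N(s\sigma)^N$.

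The point $e=A+tZ$ has coordinates $(1,t)$. Expand \eqref{eq:nabla} at $(1-\theta s,t-\theta\sigma)$, using $N\equiv-1\pmod p$. We find that the required coefficient is $\Delta^{N-1}$ times
\[
\sum_{i+j\leq3}c_{i+j}\Bigl(-(j+1)\,[t^i]\mu^t(s^j\sigma^i)\;Z+(i+1)\,[t^{i+1}]\mu^t(s^j\sigma^i)\;A\Bigr).
\]
By \eqref{eq:line},
\[
\mu^t(s^j\sigma^i)=m(s^j\sigma^i)+\int_0^t\lambda\bigl(s^j(\sigma+\theta)^i\bigr)\,d\theta+\frac{\Delta\,t^{i+1}}{(i+1)(i+j+2)} .
\]
Its coefficient of $t^i$ is $m(s^j)$ for $i=0$, and $\lambda(s^j\sigma)$ for $i\geq1$. So the $Z$-component is $m(a)+\lambda(\sigma(b-a))$. The $A$-component is
\[
\sum_{i+j\leq3}c_{i+j}\Bigl(\lambda(s^j)+\frac{\Delta}{i+j+2}\Bigr)=\lambda(r)-\Delta\int_0^1sa\,ds=\lambda(r).
\]
These are the components of \eqref{eq:rho}.
\end{proof}

\emph{From now on $p\geq p_0$, where $p_0=\max\{n_0+1,11\}$, and $K=K(\FF_p)$.} We regard $\alpha$ and $\beta$ as homomorphisms $K\to\FF_p$, through the projection $(e,\mu)\mapsto e$.

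\begin{corollary}\label{co:U}
There is a polynomial function $U\colon K\to\FF_p$, of weight at most $2p-1$, such that for all $g,h\in K$
\[
\sum_{t\in\FF_p}U(gh^t)=\begin{cases}-\alpha(g)&\text{if $\alpha(h)=0$ and $\beta(h)\neq0$,}\\ 0&\text{otherwise.}\end{cases}
\]
\end{corollary}

\begin{proof}
Reduce modulo $p$ the covariant $C$ of Proposition \ref{pr:C}, with $N=p-1$. By Proposition \ref{pr:S}, the coefficient of $t^N$ in $(C-S)(g\,h(t))$ vanishes when $\Delta\neq0$. It is a polynomial in the data of the line, so it vanishes identically. The first component of $\nabla\chi$ is $\alpha^N\beta^{N-1}$. Hence the first components $C_1$ and $S_1$ satisfy
\[
\sum_{t\in\FF_p}(C_1-S_1)(gh^t)=\Delta\,\alpha(h)^N\beta(h)^{N-1}.
\]
On the other hand, $\sum_t(\alpha\beta^N)(gh^t)=-\Delta\,\beta(h)^{N-1}$. So $U=\alpha\beta^N+C_1-S_1$ has sum $-\Delta\,\beta(h)^{N-1}\bigl(1-\alpha(h)^N\bigr)$. It remains to note that $\Delta=\alpha(g)\beta(h)$ when $\alpha(h)=0$.
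\end{proof}

\bigskip

\section{From sums along lines to finite \texorpdfstring{$p$}{p}-groups}\label{se:groups}

The function $U$ is exactly what is needed to lift $\alpha$ to a function modulo $p^2$ with zero sum on every line whose direction has nonzero image in $V$.

Let $K_0=\ker\alpha\cap\ker\beta$. For $c\in\FF_p$, let $[c]\in\ZZ/p^2\ZZ$ be the $p$th power of any lift of $c$. Define
\[
F\colon K\longrightarrow\ZZ/p^2\ZZ,\qquad F(g)=[\alpha(g)]+pU(g).
\]
Since $[-c]=-[c]$, we have $\sum_{c\in\FF_p}[c]=0$. Corollary \ref{co:U} then gives
\begin{equation}\label{eq:sumF}
\sum_{t=0}^{p-1}F(gh^t)=\begin{cases}pF(g)&\text{if $h\in K_0$,}\\0&\text{if $h\notin K_0$.}\end{cases}
\end{equation}

Let $K$ act on the functions $K\to\ZZ/p^2\ZZ$ by $(h\cdot\xi)(g)=\xi(gh)$, and let $M$ be the submodule generated by $F$. As $K_0$ is normal, \eqref{eq:sumF} holds for every element of $M$ in place of $F$. Hence, in the finite $p$-group $M\rtimes K$,
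\begin{equation}\label{eq:power}
(\xi,h)^p=\begin{cases}(p\xi,1)&\text{if $h\in K_0$,}\\1&\text{if $h\notin K_0$.}\end{cases}
\end{equation}
Let $h_1=((1,0),0)$ and $h_2=((0,1),0)$ in $K$, and put
\[
x=(0,h_1),\qquad y=(F,h_2),\qquad G=\langle x,y\rangle\leq M\rtimes K .
\]
The group $G$ maps onto $K/K_0\simeq\FF_p^2$, and it has two generators, so the kernel of this map is $\Phi(G)$.

\begin{proposition}\label{pr:G}
The group $G$ has class at most $2p$. There are a central element $z$ of order $p$ and a function $\vartheta\colon G\to\FF_p$, with $g^p=z^{\vartheta(g)}$ for all $g\in G$, such that:
\begin{enumerate}
\item[(i)] $\vartheta$ vanishes outside $\Phi(G)$;
\item[(ii)] $\vartheta$ restricts to a homomorphism on $\Phi(G)$, and $\vartheta(xyx^{-1}y^{-1})=1$;
\item[(iii)] $\vartheta$ is constant on the cosets of $\gamma_3(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathfrak a$ be the augmentation ideal of $\ZZ K$. The function $[\alpha]$ is given by a polynomial of degree $p$ in an integer lift of $\alpha$, and $U$ has weight at most $2p-1$. Hence $\mathfrak a^{2p}M=0$. The subgroups $\mathfrak a^{n-1}M\rtimes\gamma_n(K)$ form a central series of $M\rtimes K$, so the class is at most $2p$.

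Modulo $p$, every $\xi\in M$ is a linear combination $\bar\xi$ of $\alpha$ and the constant $1$. The map $(\xi,h)\mapsto(\bar\xi,hK_0)$ is a homomorphism from $G$ to the group $(\FF_p\alpha+\FF_p)\rtimes(K/K_0)$, which has class $2$.

The coefficient of $\alpha$ in $\bar\xi$ is a homomorphism on $G$. It equals $\beta(h)$, as it does so on $x$ and $y$. Thus $\bar\xi$ is a constant for $g=(\xi,h)\in\Phi(G)$. Let $\vartheta(g)$ be this constant, and put $\vartheta(g)=0$ for $g\notin\Phi(G)$. Then $\vartheta$ is additive on $\Phi(G)$, and (i) and (iii) hold.

With $h=h_1h_2h_1^{-1}h_2^{-1}\in K_0$, we have $xyx^{-1}y^{-1}=(h_1\cdot F-h\cdot F,\,h)$, and $h_1\cdot F-h\cdot F\equiv1\pmod p$. This gives (ii). Finally, let $z=(p,1)$, where $p$ denotes the constant function. By \eqref{eq:power}, $g^p=z^{\vartheta(g)}$ for all $g\in G$. In particular $z\in G$, and it is central of order $p$.
\end{proof}

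To locate $z$ in the lower central series, we use iterated differences of the $p$th power. In the free group on $x_1,\ldots,x_n$, put $\partial_iw=w\cdot(w|_{x_i=1})^{-1}$ and
\[
b_n=\partial_n\cdots\partial_1\bigl((x_1\cdots x_n)^p\bigr).
\]
For $I\subseteq\{1,\ldots,n\}$, let $x_I$ be the product of the $x_i$, $i\in I$, in increasing order. Then $b_n$ is a product, in some order, of the elements $x_I^{\,p}$, each taken once with exponent $(-1)^{n-\lvert I\rvert}$.

The word $b_n$ becomes trivial when any $x_i$ is set equal to $1$. Such a word is a product of commutators each of which involves all the variables (see \cite[Chapter 3, \S3]{Neumann}). Therefore, in any group $H$,
\begin{equation}\label{eq:weight}
b_n(g_1,\ldots,g_n)\in\gamma_{n_1+\cdots+n_n}(H)\qquad\text{if }g_i\in\gamma_{n_i}(H)\text{ for all }i .
\end{equation}

\begin{lemma}\label{le:depth}
Let $H=\langle x,y\rangle$ be a noncyclic finite $p$-group in which all the elements outside $\Phi(H)$ have order $p$, and let $c\in\gamma_2(H)$. Then
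\[
c^p=b_{2p-1}(c,\underbrace{x,\ldots,x}_{p-1},\underbrace{y,\ldots,y}_{p-1})\in\gamma_{2p}(H).
\]
\end{lemma}

\begin{proof}
The products $x_I$ take the values $c^{\epsilon}x^iy^j$, with $\epsilon\in\{0,1\}$ and $0\leq i,j\leq p-1$. These lie outside $\Phi(H)$ unless $i=j=0$. So only $I=\{1\}$ contributes, with exponent $+1$. Now apply \eqref{eq:weight}.
\end{proof}

\begin{theorem}\label{th:Hughes}
For every prime $p\geq p_0$, there is a two-generator finite $p$-group $G$ of class $2p$ with $H_p(G)=\Phi(G)\neq1$. In particular, $\lvert G:H_p(G)\rvert=p^2$.
\end{theorem}

\begin{proof}
Take the group $G$ above. By Proposition \ref{pr:G}, the elements with $g^p\neq1$ form the complement in $\Phi(G)$ of a subgroup of index $p$, so they generate $\Phi(G)$. By Lemma \ref{le:depth}, $z=(xyx^{-1}y^{-1})^p$ lies in $\gamma_{2p}(G)$, so the class is exactly $2p$.
\end{proof}

\begin{remark}\label{re:least}
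No two-generator counterexample has smaller class. Let $H$ be a two-generator finite $p$-group with $H_p(H)\neq1$ of index greater than $p$. The quotient $H/H_p(H)$ has exponent $p$, so it is noncyclic and $H_p(H)\leq\Phi(H)$. Then $H$ is generated by elements of order $p$, so $\Phi(H)=\gamma_2(H)$. Lemma \ref{le:depth} gives $\gamma_{2p}(H)\neq1$.
\end{remark}

\bigskip

\section{The Lie ring of \texorpdfstring{$B(2,p)$}{B(2,p)}}\label{se:Lie}

Although the group $G$ of Section \ref{se:groups} does not have exponent $p$, its Lie ring satisfies the relations of Magnus and Sanov.

\begin{proposition}\label{pr:Engel}
The Lie ring $\cL(G)$ is a $(p-1)$-Engel Lie algebra over $\FF_p$.
\end{proposition}

\begin{proof}
All $p$th powers lie in $\langle z\rangle\leq\gamma_{2p}(G)$, and $\vartheta$ vanishes on $\gamma_{2p}(G)$. Hence $p\cL(G)=0$.

We recall the usual derivation of the Engel identity. Under the Magnus map $x_i\mapsto1+X_i$ modulo $p$, the element $x_I^{\,p}$ goes to $1+(\sum_{i\in I}X_i)^p$ plus terms of higher degree. So the component of degree $p$ of $b_p$ is, modulo $p$,
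\[
\sum_{\pi\in S_p}X_{\pi(1)}\cdots X_{\pi(p)}=\sum_{\pi\in S_{p-1}}[X_p,X_{\pi(1)},\ldots,X_{\pi(p-1)}].
\]
This is the linearized $(p-1)$-Engel polynomial. Let $g_i\in\gamma_{n_i}(G)$ for $1\leq i\leq p$, and put $n=n_1+\cdots+n_p$. The value of this polynomial on the classes of the $g_i$ is the class of $b_p(g_1,\ldots,g_p)$ in $\gamma_n(G)/\gamma_{n+1}(G)$. Moreover,
\[
b_p(g_1,\ldots,g_p)=z^{d},\qquad d=\sum_{I}(-1)^{p-\lvert I\rvert}\vartheta(g_I).
\]

If $n<2p$, then $z\in\gamma_{n+1}(G)$, and the value is zero. Let $n\geq2p$. If some $n_i\geq3$, the terms of $d$ cancel in pairs by Proposition \ref{pr:G}(iii). Otherwise all $n_i=2$, and $d=0$ because $\vartheta$ is additive on $\Phi(G)$. So the linearized identity holds in $\cL(G)$. As $(p-1)!$ is invertible, the Engel identity follows.
\end{proof}

\begin{theorem}\label{th:Lie}
For every prime $p\geq p_0$, the natural epimorphism
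\[
\cE(2,p)\longrightarrow\cL\bigl(B(2,p)\bigr)
\]
has a nonzero kernel in degree $2p$.
\end{theorem}

\begin{proof}
In the free group on $x_1,x_2$, consider the word
\[
w=b_{2p-1}\bigl(x_1x_2x_1^{-1}x_2^{-1},\underbrace{x_1,\ldots,x_1}_{p-1},\underbrace{x_2,\ldots,x_2}_{p-1}\bigr).
\]
By \eqref{eq:weight}, it lies in the $2p$th term of the lower central series. So it defines an element of degree $2p$ of the free Lie ring, and hence an element $\bar w$ of $\cE(2,p)$. The word $w$ is a product of $p$th powers, so $\bar w$ maps to zero in $\cL(B(2,p))$.

By Proposition \ref{pr:Engel}, there is a homomorphism $\cE(2,p)\to\cL(G)$ that takes the generators to the classes of $x$ and $y$. By Lemma \ref{le:depth}, it takes $\bar w$ to the class of $w(x,y)=z$. This class is nonzero because $\gamma_{2p+1}(G)=1$. Hence $\bar w\neq0$.
\end{proof}

The algebra $\cE(2,p)$ is finite by Kostrikin's theorem \cite{Kostrikin59}, and the largest finite two-generator group $R(2,p)$ of exponent $p$ has the same order as $\cL(B(2,p))$. So the Engel bound for this order, which is attained for $p=5$, is attained for at most finitely many primes.

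\begin{corollary}
For every prime $p\geq p_0$, we have $\lvert R(2,p)\rvert<\lvert\cE(2,p)\rvert$.\qed
\end{corollary}

\end{document}
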